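\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
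\newcommand{\Lie}{\mathrm{Lie}\,}
\newcommand{\Oet}{\Omega^{\textrm{\'et}}}
\newcommand{\dem}{\noindent\emph{Proof : }}
\newcommand{\CVD}{$\Box$\medskip}

\begin{document}
\setcounter{tocdepth}{2}

\title[Equations solvable at a single prime]{Rank One Differential Equations over Number Fields\\ Solvable at a Single Prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a curve over a number field. We prove that a rank one Fuchsian equation on $X$, with rational exponents, has algebraic solutions as soon as it is $p$-adically solvable at \emph{one} place of good reduction. The theorem of Chudnovsky and Andr\'e reaches this conclusion from a hypothesis at almost all places. For equations with arbitrary singularities we determine the span of the solvable ones, modulo those with elementary solutions. It is zero unless the Jacobian has a factor of Albert type IV. In any rank, we deduce that a connection on a smooth projective variety over a number field, convergent at one place of good reduction, has a differential Galois group with unipotent radical. No Frobenius structure is assumed. The proofs rest on an analytic subgroup theorem for $p$-adic homomorphisms from a universal vector extension to an arbitrary commutative algebraic group.
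\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsubsection{}\label{questions}
Fix a prime $p$ and an embedding $\Qb\subset\Cp$. Let $X$ be a smooth projective connected curve over $\Qb$ with good reduction, and let $\omega$ be a rational differential form on $X$. The equation
\begin{equation}\label{equation}
dy=\omega\cdot y
\end{equation}
is called \emph{solvable} if its generic radius of convergence is $1$, that is, if its solutions converge on a whole residue disk (cf. \ref{def solvable}). We consider three questions.
\begin{enumerate}
\item For which $\omega$ is \eqref{equation} solvable?
\item Does a solvable Fuchsian equation with rational exponents have finite order for the tensor product?
\item In higher rank, what does solvability at a single prime impose on the differential Galois group?
\end{enumerate}

\subsubsection{\textbf{The local theory}}
Over the Robba ring the first two questions are settled. Following Robba \cite{Ro}, Matsuda \cite{Ma}, and Chiarellotto and Christol \cite{CC}, Pulita \cite{Pu} proves that a solvable rank one module has, in a suitable basis, a solution equal to $T^{a}$ times a $\boldsymbol{\pi}$-exponential, with $a\in\Z_p$. The second factor comes from an Artin-Schreier-Witt character, so the module has finite order when $a$ is rational.

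In positive genus this fails. On an ordinary elliptic curve over $\Q_p$, the unit root line in $H^1_{\mathrm{dR}}$ exponentiates to a continuous family of solvable connections without singularities (cf. \ref{sharpness}). Our problem is to decide whether such families contain equations with \emph{algebraic} coefficients. This is a problem of transcendence.

\subsubsection{\textbf{Almost all primes}}
D.~and G.~Chudnovsky \cite{Ch} and Andr\'e \cite{An} proved Grothendieck's conjecture in rank one: if the $p$-curvature of \eqref{equation} vanishes for almost all $p$, then $y$ is algebraic. Bost \cite{Bo} extended this to foliations. These proofs add up small contributions from infinitely many primes, and they give no information on any given prime. A statement involving a single place is known at infinity. By Bost and K\"unnemann \cite[\S3]{BK}, a line bundle with connection on an abelian variety over $\Qb$ has finite order if its monodromy is unitary for one complex embedding.

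\subsubsection{}
We prove that a single finite place is enough (Theorem \ref{one prime}):

\smallskip
\emph{If $\omega$ has at most simple poles, with rational residues, and if \eqref{equation} is solvable, then $y$ is an algebraic function.}
\smallskip

\noindent So, for such an $\omega$, a transcendental solution has generic radius of convergence smaller than $1$ at \emph{every} place of good reduction.

This follows from a result on arbitrary forms. Call $\omega$ \emph{elementary} if it is equal to $dg+\sum c_i\,dh_i/h_i$, with $g,h_i\in\Qb(X)$ and $c_i\in\Qb$. Let $J$ be the Jacobian of $X$, and let $\Omega(J)$ be the space of all rational forms modulo the elementary ones. The center $Z$ of $\End(J)\otimes\Q$ acts on $\Omega(J)$. Let $\Oet(J)$ be the sum of the eigenspaces for those characters of $Z$ above which all the eigenvalues of Frobenius are $p$-adic units (cf. \ref{def etale}). Then (Theorem \ref{main}):

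\smallskip
\emph{The $\Q$-span of the classes of solvable forms is exactly $\Oet(J)$.}
\smallskip

\noindent If $Z$ is totally real this space is zero. Every solvable equation then has a solution $e^g\prod h_i^{c_i}$, as it does on the projective line.

For question (3) we obtain, in every rank and dimension (Theorem \ref{radical}):

\smallskip
\emph{If an integrable connection on a smooth projective variety over $\Qb$ with good reduction is solvable, then the radical of its differential Galois group is unipotent.}
\smallskip

\noindent This is the conclusion of Grothendieck's global monodromy theorem \cite[1.3.8]{De}, and of its analogue for overconvergent $F$-isocrystals, due to Crew \cite[\S4]{Cr}. Here the algebraicity of the coefficients replaces the Frobenius structure.

\subsubsection{\textbf{The method}}
Write $\omega$ as the pull-back of an invariant form on a generalized Jacobian $G$. This form has a $p$-adic class $\lambda$ in $H^1_{\mathrm{dR}}(J)\otimes\Cp$. Arguments going back to Dwork and Katz \cite{Ka1} show that solvability puts $\lambda$ in the unit root subspace. The $p$-adic version \cite{FP} of W\"ustholz's subgroup theorem \cite{Wu} does not apply to this situation, because it requires a subspace defined over $\Qb$. The position of the unit root subspace is instead a question on crystalline periods, in the sense of \cite{AF}; see \cite{SB} for conditional results on it, and \cite{MS} for a subgroup theorem concerning other $p$-adic periods of $1$-motives.

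We write the condition as $\sum c_i\Phi^{*i}\lambda=0$, where $\Phi$ is the Frobenius and the $c_i$ are algebraic. It then says that an algebraic invariant form on a power of $G$ vanishes along a $p$-adic analytic subgroup, which lifts the graph of the powers of Frobenius. We prove that such a vanishing always comes from an algebraic subgroup (Theorem \ref{subgroup}). Tori must be allowed in $G$, since they carry the differentials of the third kind.

The general scheme of the proof is that of Baker and W\"ustholz, with extrapolation on division points (cf. \cite{BW}) and Philippon's zero estimate \cite{Ph}. Two further points are needed. First, the analytic subgroup lies over a \emph{complete} variety in characteristic $p$. A section with one zero of high order is therefore small along the whole subgroup, even in distant residue disks (Lemma \ref{schwarz}). Second, the torsion points of this subgroup do not form a Galois stable set. We overcome this by placing the zeros on a sparse set that meets every coset of every large cyclic subgroup (Lemma \ref{sparse}).

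\subsubsection{\textbf{Organization of the paper}}
Sections \ref{notations}, \ref{groups} and \ref{Omega} fix the notation. In Section \ref{lifting} we lift homomorphisms from characteristic $p$. Sections \ref{section schwarz}, \ref{torsion} and \ref{section subgroup} contain the transcendence argument. The classification is stated in Section \ref{survey} and proved in Section \ref{proofs}; this answers questions (1) and (2) of \ref{questions}. Question (3) is treated in Section \ref{higher rank}, and Section \ref{complements} gives further consequences and examples.

\specialsection{\textbf{Definitions and Notations}}

\subsection{General notations}\label{notations}
The letter $K$ denotes a number field in $\Qb$ over which the objects under consideration are defined. We enlarge it when convenient. Let $F$ be its closure in $\Cp$, with ring of integers $\O$, uniformizer $\varpi$, and residue field $k=\mathbb{F}_q$. For an $\O$-scheme $\mathcal{Y}$ we write $\widehat{\mathcal{Y}}$ for the $p$-adic completion. An index $k$ denotes the special fiber. A smooth projective variety has \emph{good reduction} if, for some $K$, it has a smooth projective model over $K\cap\O$. We set $\Hom^0:=\Hom\otimes\Q$ and $\End^0:=\End\otimes\Q$.

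\begin{definition}\label{def solvable}
Let $X$ be a curve with good reduction. A rational form $\omega$ on $X$ is \emph{solvable} if \eqref{equation} has a nonzero analytic solution on some residue disk containing no pole of $\omega$.
\end{definition}

Choose $x_0\in X(K)$ in this disk, and a local coordinate $t$ of the model vanishing at $x_0$, so that the disk is $|t|<1$. The solution with $y(x_0)=1$ has no zero in the disk. Its Newton polygon then shows that
\begin{equation}\label{integral}
y\in 1+t\O[[t]]\;.
\end{equation}
Hence the functions $y^{-1}(d/dt)^n(y)/n!$ have Gauss norm $\leq 1$, and the generic radius of convergence is $1$. Conversely, if the generic radius is $1$, Dwork's transfer theorem gives convergence on every residue disk without poles. So \ref{def solvable} is the usual notion.

\subsection{Commutative groups and their models}\label{groups}
All algebraic groups in this section are commutative and connected. Such a group $G$ is an extension $\pi:G\to A$ of an abelian variety by a connected affine group. We call $G$ \emph{good} if, over $F$, the variety $A$ extends to an abelian scheme $\cA$ over $\O$ and the affine part is $\Gm^r\times\Ga^s$. Products and quotients of good groups are good. A \emph{model} of $G$ is an extension $\cG$ of $\cA$ by $\Gm^r\times\Ga^s$ over $\O$, with generic fiber $G_F$.

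One has $\Ext(\cA,\Gm)=\cA^\vee(\O)=A^\vee(F)$, and $\Ext(\cA,\Ga)=H^1(\cA,\O_\cA)$ is a lattice in $\Ext(A_F,\Ga)$. Therefore models exist, they can be enlarged by rescaling the coordinates of $\Ga^s$, and every homomorphism of good groups extends to given models after multiplication by a power of $p$.

Let $S$ be a flat, $p$-adically complete $\O$-algebra. The exponential identifies $p^2\Lie\cG\otimes S$ with the kernel of $\cG(S)\to\cG(S/p^2)$. There is an integer $c$, independent of $S$, such that $p^cx$ lies in this kernel whenever $x\in\cG(S)$ is zero modulo $\varpi$. Thus
\begin{equation}\label{log}
\log x\in p^{-c}\,\Lie\cG\otimes S\;,\qquad\textrm{if }x\equiv 0\bmod\varpi\;.
\end{equation}
If $S$ is formally smooth over $\O$ and $\xi$ is an invariant form, then $x^*\xi=d(\xi(\log x))$.

For an abelian scheme $\cB$ with generic fiber $B$, let $\cB^\natural$ be its universal vector extension. It is a model of $B^\natural$. The space of invariant forms on $B^\natural$ is identified with $H^1_{\mathrm{dR}}(B)$: if the $e_i$ are local sections of $B^\natural\to B$, then $\eta$ corresponds to the \v{C}ech cocycle $(e_i^*\eta,\ \eta(e_i-e_l))$ (cf. \cite{MM}).

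\subsection{Differentials modulo elementary differentials}\label{Omega}
Let $A$ be an abelian variety over $\Qb$. Consider pairs $(G,\xi)$, where $G$ is an extension of $A$ by a connected affine group and $\xi$ is an invariant form on $G$. Two pairs are \emph{equivalent} if $\xi-\xi'$ vanishes on a subgroup of $G\times_AG'$ that maps onto $A$. In particular $(G,h^*\xi')$ is equivalent to $(G',\xi')$, for every homomorphism $h:G\to G'$ over $A$.

\begin{definition}
We denote by $\Omega(A)$ the $\Qb$-vector space of equivalence classes, the sum being $(G\times_AG',\xi+\xi')$.
\end{definition}

Pull-back of extensions makes $\Omega$ a contravariant functor. It is additive, because the group law gives a homomorphism $u^*G\times_{A'}v^*G\to(u+v)^*G$, for all $u,v:A'\to A$. So $\Omega(A)$ is a right $\End^0(A)$-module. The class of $(G,\xi)$ is zero if and only if $\xi$ comes from an affine quotient of $G$.

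Now let $J$ be the Jacobian of $X$. We use Rosenlicht's theory \cite[Ch.~V]{Se1}. A form $\omega$ with poles bounded by a modulus $\mathfrak{m}$ is equal to $\alpha^*\xi$, for a unique invariant form $\xi$ on the generalized Jacobian $J_{\mathfrak{m}}$. Here $\alpha$ is the canonical rational map from $X$ to $J_{\mathfrak{m}}$. Moreover every rational map from $X$ to a commutative group factors, up to translation, through some $J_{\mathfrak{m}}$. Let $[\omega]\in\Omega(J)$ be the class of $(J_{\mathfrak{m}},\xi)$. Since connected affine groups are products of copies of $\Gm$ and $\Ga$, we get
\begin{equation}\label{elementary}
[\omega]=0\quad\Longleftrightarrow\quad\omega=dg+\sum c_i\frac{dh_i}{h_i}\;,\qquad g,h_i\in\Qb(X),\ c_i\in\Qb\;.
\end{equation}
Every extension of $J$ by such a group has a rational section along $X$. Hence every class in $\Omega(J)$ is of the form $[\omega]$.

\subsubsection{}
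Suppose that $X$ has good reduction, and that all endomorphisms of $J$ are defined over $K$. Let $Z$ be the center of $E:=\End^0(J)$, and let $\varphi$ be the $q$-Frobenius endomorphism of $J_k$. It is central in the semi-simple algebra $\End^0(J_k)\supset E$, so $Z[\varphi]$ is a product of number fields. We have the eigenspace decomposition $\Omega(J)=\oplus_\tau\Omega(J)_\tau$, over the ring morphisms $\tau:Z\to\Qb$.

\begin{definition}\label{def etale}
We call $\tau$ \emph{\'etale} if $|\rho(\varphi)|=1$ for every ring morphism $\rho:Z[\varphi]\to\Qb\subset\Cp$ extending $\tau$. We set
\begin{equation}
\Oet(J):=\bigoplus_{\tau\textrm{ \'etale}}\Omega(J)_\tau\;.
\end{equation}
\end{definition}
Enlarging $K$ replaces $\varphi$ by a power, and does not change this notion.

\begin{lemma}\label{conjugate}
If $\tau$ is \'etale, then its complex conjugate is not. In particular $\Oet(J)=0$ if $Z$ is a product of totally real fields.
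\end{lemma}
\dem If $\rho$ extends $\tau$, then $\bar\rho$ extends $\bar\tau$. By Weil's theorem $\bar\rho(\varphi)=q/\rho(\varphi)$. \CVD

\specialsection{\textbf{A subgroup theorem for lifted homomorphisms}}

In this part $G$ is a good group, with model $\pi:\cG\to\cA$, and $\cB$ is an abelian scheme over $\O$ with generic fiber $B$.

\subsection{Lifting homomorphisms}\label{lifting}
We set
\begin{equation}
\Hom^\natural(B,G):=\Hom(\widehat{\cB}^\natural,\widehat{\cG})\otimes\Q\;,
\end{equation}
where $\Hom$ is taken in formal group schemes. By Section \ref{groups} this space does not depend on the model, and is functorial in $G$. For a homomorphism $j$, the composite $B_k^\natural\to G_k\to A_k$ kills the vector subgroup of $B_k^\natural$. It induces $\bar j:B_k\to A_k$.

\begin{lemma}\label{mod p}
Two homomorphisms $B_k^\natural\to G_k$ inducing the same map $B_k\to A_k$ become equal after multiplication by $p$.
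\end{lemma}
\dem Their difference has values in $\Gm^r\times\Ga^s$. The group $B_k^\natural$ has no nontrivial character, and $p$ kills $\Ga^s$. \CVD

The next statement is a form of the crystalline nature of the universal extension (cf. \cite{MM}). We include the proof for general $G$.

\begin{proposition}\label{lift}
The map $j\mapsto\bar j$ is a bijection $\Hom^\natural(B,G)\to\Hom^0(B_k,A_k)$.
\end{proposition}
\dem Let $u:B_k\to A_k$. By Drinfeld's rigidity lemma \cite[1.1.3]{Ka2}, a nonzero multiple of $u$ lifts to $\O/p^2$. The extensions of $\cB_{\O/p^2}$ by $\Gm^r\times\Ga^s$ form a finite group. So a further multiple lifts to a homomorphism $\iota:\cB_{\O/p^2}\to\cG_{\O/p^2}$.

On flat $p$-adically complete $\O$-algebras consider the group functor
$$S\longmapsto\{(b,x)\in\cB(S)\times\cG(S)\;|\;x\equiv\iota(b)\bmod p^2\}\;.$$
Since $\cG$ is smooth, $\iota$ lifts as a map on each affine open of $\widehat{\cB}$. Two lifts differ by the exponential of a section of $p^2\Lie\cG$. The functor is therefore represented by an extension of $\widehat{\cB}$ by the formal vector group attached to $p^2\Lie\cG$. The universal property, applied modulo each power of $\varpi$, maps $\widehat{\cB}^\natural$ to this extension. Projecting to $\widehat{\cG}$ gives a lift of a nonzero multiple of $u$.

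Suppose now that $\bar j=0$. By \ref{mod p}, $pj$ is zero modulo $\varpi$. By \eqref{log}, $\log(pj)$ is a homomorphism from $\widehat{\cB}^\natural$ to a formal vector group. Its restriction to the vector subgroup of $\widehat{\cB}^\natural$ is linear, and the push-out of the universal extension by this linear map is split. By universality the linear map is zero. So $\log(pj)$ factors through the proper formal scheme $\widehat{\cB}$, and it vanishes. Hence a nonzero multiple of $j$ is zero. \CVD

In particular $\End^0(B_k)=\Hom^\natural(B,B^\natural)$ acts on the right on $H^1_{\mathrm{dR}}(B)$, and this extends the action of $\End^0(B)$.

\subsection{A Schwarz lemma}\label{section schwarz}
Let $W$ be a subspace of $\Lie G_F$, and put $\Lambda:=W\cap p^2\Lie\cG$. Let $j:\widehat{\cB}^\natural\to\widehat{\cG}$ be a homomorphism such that
\begin{equation}\label{small}
dj(\Lie\cB^\natural)\subset p\Lambda\;.
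\end{equation}
Let $\Theta$ be a line bundle on $\cA$. Let $F'/F$ be a finite extension, with ring of integers $\O'$, and let $s$ be a section of $\pi^*\Theta^D$ on $G_{F'}$, with $D\geq 1$. The integral structure of $\Theta$ defines $|s(x)|$ for $x\in\cG(\O_{\Cp})$. We write $\|s\|$ for the supremum of these numbers, which is finite. We say that $s$ \emph{has order $\geq T$ along $W$ at $x$} if $z\mapsto s(x+\exp z)$, for $z\in W$, has order $\geq T$ at $0$.

\begin{lemma}[key lemma]\label{schwarz}
There is a constant $c_0$, depending only on $j$ and $\Theta$, with the following property. Let $x\in\cG(\O')$ and $b\in\cB^\natural(\O')$. If $s$ has order $\geq T$ along $W$ at $x+j(b)$, then
\begin{equation}
|s(x+\exp z)|\leq|p|^{T-c_0D}\,\|s\|\;,\qquad\textrm{for all }z\in p\Lambda\otimes\O_{\Cp}\;.
\end{equation}
\end{lemma}
\dem We extend scalars to $\O'$, and still write $k$ for the residue field. Cover $\widehat{\cB}$ by finitely many nonempty affine opens $U_i$, with sections $e_i:U_i\to\widehat{\cB}^\natural$. Let $\widehat{\Lambda}$ be the formal affine space attached to $\Lambda$, and define
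$$J_i:U_i\times\widehat{\Lambda}\longrightarrow\widehat{\cG}\;,\qquad J_i(u,z):=x+j(e_i(u))+\exp(pz)\;.$$
On the vector subgroup of $\widehat{\cB}^\natural$ we have $j=\exp\circ\,dj$, since these two homomorphisms have the same differential. By \eqref{small}, $z_{il}:=dj(e_i-e_l)/p$ has values in $\widehat{\Lambda}$, and
\begin{equation}\label{glue}
J_i(u,z)=J_l(u,z+z_{il}(u))\;,\qquad u\in U_i\cap U_l\;.
\end{equation}
The reduction of $\pi\circ J_i$ is $(u,z)\mapsto\beta(u)$, where $\beta:B_k\to A_k$ is a translate of $\bar j$.

Let $\mu$ be the maximum of the sup norms of the sections $J_i^*s$. The points $x+\exp z$ of the statement lie in the image of some $J_i$, so it is enough to bound $\mu$. We may assume $\mu\neq 0$ and, after scaling $s$, that $\mu=1$.

The reduction $\bar s_i$ of $J_i^*s$ is a polynomial in $z$, whose coefficients are sections of $\beta^*\Theta^D$ on $U_{i,k}$. By \eqref{glue} these polynomials differ by translations in $z$. As $B_k$ is integral, they all have the same degree $d\geq 0$, and their homogeneous parts of degree $d$ agree on overlaps. So some monomial $z^I$ of degree $d$ has as coefficient a nonzero \emph{global} section $a$ of $\beta^*\Theta^D$ on $B_k$.

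Write $b=e_i(u_0)+v$, with $v$ in the vector subgroup. Then $x+j(b)=J_i(u_0,z_0)$, with $z_0=dj(v)/p$. Since $dj$ has values in $W$, near $(u_0,z_0)$ we have $J_i=J_i(u_0,z_0)+\exp(w)$, where $w$ is a $W$-valued power series without constant term. Hence $J_i^*s$ has multiplicity $\geq T$ at $(u_0,z_0)$, and $\bar s_i$ has multiplicity $\geq T$ at the reduced point. The section $a$ is the divided derivative of $\bar s_i$ of order $I$ with respect to $z$. It therefore has multiplicity $\geq T-d$ at a point of $B_k$.

The multiplicity of an effective divisor at a point is at most its degree in a fixed projective embedding of $B_k$. For the divisor of $a$ this degree is $c_0D$, where $c_0$ is the degree of $\bar j^*\Theta$. Thus
$$d\geq T-c_0D\;.$$
Finally, restrict to a nonempty affine open of $U_i$ which $\beta$ maps into an open of $\cA$ where $\Theta$ is trivial. There $s(x+j(e_i(u))+\exp z)$ is a function of $u$ and of $z\in\widehat{\Lambda}$, of norm $\leq\|s\|$. Substituting $pz$ for $z$, we see that the coefficient of $z^I$ in $J_i^*s$ has norm $\leq|p|^d\|s\|$. This norm is $1$, because $a\neq 0$. So $\mu=1\leq|p|^d\|s\|$. \CVD

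\subsection{Torsion points}\label{torsion}

\begin{lemma}\label{sparse}
Let $\Gamma$ be an abelian group of order $M$, and let $0<n\leq M$. There is a subset $\Sigma\subset\Gamma$, with at most $1+2M(\log M)/n$ elements, which meets every coset of every cyclic subgroup of order $\geq n$.
\end{lemma}
\dem Choose $m=1+\lfloor 2M(\log M)/n\rfloor$ elements independently and uniformly. A given coset is missed with probability at most $e^{-mn/M}<M^{-2}$, and there are at most $M^2$ cosets to consider. \CVD

We denote by $h$ the absolute logarithmic Weil height on projective space.

\begin{lemma}\label{heights}
Let $G\subset\mathbb{P}^\nu$ be an immersion defined over $K$, and let $\ell$ be a prime. There is a constant $c_1$ such that, for every power $N>1$ of $\ell$ and for $L:=K(G[N])$, one has
$$h(\sigma)\leq N^{c_1}\quad\textrm{for all }\sigma\in G[N]\;,\qquad\log|\mathrm{disc}\,L|\leq c_1[L:\Q]\log N\;.$$
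\end{lemma}
\dem The map $[\ell]:G\to G$ is finite. Each point has an affine neighborhood $V$ such that some linear form $X'$ has no zero on $[\ell]^{-1}(V)$. The coordinates $X_i/X'$ are then integral over $\O(V)$. Finitely many such $V$ cover $G$, so $h(x)+1\leq c\,(h(\ell x)+1)$ for all $x\in G(\Qb)$, with a constant $c$. Iterating gives the first bound.

The field $L$ is Galois over $K$, of degree $N^{O(1)}$. It is unramified outside a finite set of places independent of $N$, because $G$ spreads out to an extension of an abelian scheme by a torus and a vector group. The second bound follows from Hensel's estimate of the different \cite[\S1]{Se2}. \CVD

\subsection{The subgroup theorem}\label{section subgroup}
We use the following two results.

\smallskip
\noindent\emph{Siegel's lemma} (Bombieri and Vaaler, cf. \cite[2.9.9]{BG}). Let $m<n$. A system of $m$ linear forms of height $\leq h_0$, in $n$ unknowns, over a number field $L$, has a nonzero solution in $L^n$ of height at most
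$$\frac{m}{n-m}\,(h_0+\log n)+\frac{\log|\mathrm{disc}\,L|}{2[L:\Q]}\;.$$

\noindent\emph{The zero estimate} (\cite[Th.~2.1]{Ph}, for a finite subgroup). Let $G\subset\mathbb{P}^\nu$ have dimension $g$, let $W\subset\Lie G$ be a subspace, and let $\Gamma\subset G$ be a finite subgroup. Suppose that a form of degree $D$, not identically zero on $G$, has order $\geq gS+1$ along $W$ at all points of $\Gamma$. Then there is a connected algebraic subgroup $G'\neq G$ such that
\begin{equation}\label{zero estimate}
S^{\,\dim W/(W\cap\Lie G')}\cdot\#\bigl((\Gamma+G')/G'\bigr)\leq c\,D^{\,g-\dim G'}\;,
\end{equation}
where $c$ depends only on $G$ and on its embedding.

\begin{theorem}\label{subgroup}
Let $G$ be a good group defined over $K$, and let $\xi$ be an invariant form on $G$ defined over $K$. Let $H$ be the largest connected algebraic subgroup of $G$ on which $\xi$ vanishes. If $j\in\Hom^\natural(B,G)$ satisfies $j^*\xi=0$, then the composite
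$$B_k\xrightarrow{\;\bar j\;}A_k\longrightarrow(A/\pi(H))_k$$
is zero.
\end{theorem}
\dem By uniqueness, $H$ is defined over $K$ and its formation commutes with extension of scalars. Replacing $G$ by $G/H$, we may assume $H=0$. We suppose $\bar j\neq 0$ and look for a contradiction.

Put $g:=\dim G$. The space $W:=\ker\xi$ is a hyperplane containing the image of $dj$. We have $g\geq 2$, since otherwise $dj=0$ and so $j=0$. After multiplying $j$ by an integer, it is a homomorphism satisfying \eqref{small}.

\smallskip
\emph{Step 1: coordinates.} The morphism $\pi$ is affine. So there are an ample line bundle $\Theta$ on $A$, and sections $X_0,\ldots,X_\nu$ of $\pi^*\Theta$ over $K$, which define an immersion $G\subset\mathbb{P}^\nu$. We may assume $X_0(0)\neq 0$. Extend $\Theta$ to the regular scheme $\cA$. The $X_i$ generate $\pi^*\Theta$ on the generic fiber of $\cG$, hence
\begin{equation}\label{bounded}
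C^{-1}\leq\max_i|X_i(x)|\leq C\;,\qquad\textrm{for all }x\in\cG(\O_{\Cp})\;.
\end{equation}
From now on $C$, and the constants implied in $O(\cdot)$, depend only on the data fixed so far and on a prime $\ell\neq p$.

Choose coordinates $z=(z_1,\ldots,z_{g-1})$ on $W$ over $K$, and let $\theta(z)$ be the vector of the series $(X_i/X_0)(\exp z)\in K[[z]]$. By quasi-compactness there is a finite set of $(\nu+1)$-tuples of bihomogeneous polynomials over $K$ such that, for each $\sigma\in G(\Qb)$, one of them represents the addition near $(\sigma,0)$. Call it $R^\sigma$, and let $\delta=\delta(\sigma)$ be its degree in the first set of variables.

Let $L\supset K$ be a number field, let $\sigma\in G(L)$ have coordinate vector $\mathbf{x}_\sigma\in L^{\nu+1}$, and let $P$ be a form of degree $D$ over $L$. We write
$$P\bigl(R^\sigma(\mathbf{x}_\sigma,\theta(z))\bigr)=\sum_I\gamma_{\sigma,I}(P)\,z^I\;.$$
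The order of this series is the order of $P$ along $W$ at $\sigma$. For every place $v$ of $L$, and $|I|\leq n$, we have
\begin{equation}\label{size}
|\gamma_{\sigma,I}(P)|_v\leq C_v^{D+n}\cdot\max(1,|n!|_v^{-1})\cdot|\mathbf{x}_\sigma|_v^{\delta D}\cdot|P|_v\;.
\end{equation}
Here vectors and forms carry the maximum norm, and $C_v\geq 1$ depends only on the place of $\Q$ below $v$, with $C_v=1$ for almost all places. Indeed, $\theta$ converges near $0$ at every place, so Cauchy's inequalities give \eqref{size} at any finite set of places of $\Q$. At almost all places, the invariant derivations preserve the local rings of a smooth group model on which the $X_i/X_0$ are regular along the zero section. So $I!$ clears the denominator of the coefficient of $z^I$, in any monomial in the entries of $\theta$.

\smallskip
\emph{Step 2: the auxiliary form.} Let $N$ be a power of $\ell$, tending to infinity. Put $\Gamma:=G[N]$, $M:=\#\Gamma$, and $L:=K(\Gamma)$. We have $N^2\leq M\leq N^{2g}$. Fix an integer $a\geq g(c_1+3)$, with $c_1$ as in \ref{heights}, and set
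\begin{equation}\label{parameters}
T:=N^a\;,\qquad D:=\bigl\lceil(MT^{g-1}N^{-1/2})^{1/g}\bigr\rceil\;,\qquad S:=\bigl\lfloor T/(\log N)^2\bigr\rfloor\;.
\end{equation}
Then $D\leq 2N^2T^{1-1/g}$, so that
\begin{equation}\label{D small}
D\cdot N^{c_1}\leq 2T/N\;.
\end{equation}

The $N$-torsion of $\cG$ and of $\cB^\natural$ is finite \'etale over $\O$, and $\cB^\natural[N]=\cB[N]$. Since $\bar j$ is nonzero on $\ell$-adic Tate modules, there is a constant $c_2$ such that $j(\cB^\natural[N])$ contains a cyclic subgroup of order $\geq N/c_2$. Let $\Sigma\subset\Gamma$ be given by \ref{sparse}, for the bound $N/c_2$. Then $\#\Sigma=O(M(\log N)/N)$.

Choose $\binom{D+g}{g}\geq D^g/g!$ monomials of degree $D$ that are linearly independent on $G$. We look for a linear combination $P$ of them such that
$$\gamma_{\sigma,I}(P)=0\;,\qquad\textrm{for all }\sigma\in\Sigma,\ |I|<T\;.$$
There are at most $\#\Sigma\cdot T^{g-1}$ equations. The ratio of the number of equations to the number of unknowns is thus $O(N^{-1/2}\log N)$. By \eqref{size}, \ref{heights} and \eqref{D small}, each equation has height $O(T\log N)$. Siegel's lemma gives a solution $P$ over $L$, not identically zero on $G$, with
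\begin{equation}\label{height P}
h(P)=O\bigl(TN^{-1/2}(\log N)^2\bigr)=o(T)\;.
\end{equation}

\smallskip
\emph{Step 3: extrapolation.} We claim that, for large $N$, the form $P$ has order $\geq gS+1$ along $W$ at \emph{every} $\sigma\in\Gamma$. If not, let $n\leq gS$ be its order at some $\sigma$, and let $\gamma=\gamma_{\sigma,I}(P)\neq 0$, with $|I|=n$.

Consider any embedding $L\to\Cp$ over $K$, and let $v$ be the place it defines. It identifies $\Gamma$ with $\cG[N](\O_{\Cp})$ as a group. Whatever the embedding, the defining property of $\Sigma$ provides $b\in\cB^\natural[N]$ such that $\sigma+j(b)\in\Sigma$. The section $s:=P(X_0,\ldots,X_\nu)$ satisfies $\|s\|\leq C^D|P|_v$, by \eqref{bounded}. Let $e$ be a generator of $\Theta$ near the reduction of $\pi(\sigma)$. By Lemma \ref{schwarz}, the function $(s/e^D)(\sigma+\exp z)$ is bounded by $C^D|P|_v|p|^T$ on the polydisk $p\Lambda\otimes\O_{\Cp}$. So its Taylor coefficients of order $n$ are bounded by $C^{D+n}|P|_v|p|^T$.

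Now $R^\sigma(\mathbf{x}_\sigma,\theta(z))$ is the vector of the functions $(X_i/e)(\sigma+\exp z)$, multiplied by an invertible series $u(z)$. By \eqref{bounded} we have $|u(0)|\leq C|\mathbf{x}_\sigma|_v^\delta$. Since $n$ is the exact order, $\gamma$ is $u(0)^D$ times one of the Taylor coefficients just considered. Hence
\begin{equation}\label{gain}
|\gamma|_v\leq C^{D+n}\cdot|\mathbf{x}_\sigma|_v^{\delta D}\cdot|P|_v\cdot|p|^T\;.
\end{equation}
The embeddings over $K$ make up a proportion $1/[K:\Q]$ of all embeddings $L\to\Cp$. We apply the product formula to $\gamma$, with \eqref{gain} for these embeddings and \eqref{size} everywhere else:
$$\frac{T\log p}{[K:\Q]}\leq h(P)+\delta D\,h(\sigma)+\log n!+O(D+n)\;.$$
By \eqref{height P} and \eqref{D small}, and because $\log n!=O(T/\log N)$, the right hand side is $o(T)$. This is impossible for large $N$, and the claim follows.

\smallskip
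\emph{Step 4: conclusion.} The zero estimate gives a subgroup $G'\neq G$ satisfying \eqref{zero estimate}. If $G'\neq 0$, then $\Lie G'\not\subset W$, because $H=0$. The exponent of $S$ is then $g-\dim G'\geq 1$, so $S=O(D)$. This contradicts \eqref{D small}. If $G'=0$, then
$$M\,S^{g-1}\leq c\,D^g=O(MT^{g-1}N^{-1/2})\;,$$
so $N^{1/2}=O((\log N)^{2g-2})$. This is also false for large $N$. \CVD

\specialsection{\textbf{Classification of solvable equations with algebraic coefficients}}

Throughout this part $X$ is a smooth projective connected curve over $\Qb$ with good reduction, $J$ is its Jacobian, and $\omega$ is a rational differential form on $X$ defined over $\Qb$.

\subsection{Survey of the Results}\label{survey}

\begin{theorem}[Main Theorem]\label{main}
Let $\Oet(J)$ be as in \ref{def etale}.
\begin{enumerate}
\item If $\omega$ is solvable, then $[\omega]\in\Oet(J)$.
\item Conversely, every class in $\Oet(J)$, multiplied by a suitable power of $p$, is the class of a solvable form.
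\end{enumerate}
\end{theorem}

\begin{theorem}\label{one prime}
Suppose that $\omega$ has at most simple poles, with rational residues. If $\omega$ is solvable, then $n\omega=dh/h$ for some $n\geq 1$ and $h\in\Qb(X)^\times$. In other words, the solutions of $dy=\omega y$ are algebraic.
\end{theorem}

\begin{corollary}\label{no type IV}
Suppose that the center of $\End^0(J)$ is a product of totally real fields, that is, $J$ has no simple factor of type IV. If $\omega$ is solvable, with arbitrary poles and residues, then $dy=\omega y$ has a solution
$$y=e^{g}\cdot h_1^{c_1}\cdots h_r^{c_r}\;,\qquad g,h_i\in\Qb(X),\ c_i\in\Qb\;.$$
\end{corollary}
\dem Combine \ref{main}, \ref{conjugate} and \eqref{elementary}. \CVD

\subsection{Proofs of the statements}\label{proofs}
The statements are clear in genus zero, so we assume $J\neq 0$. We take $K$ large enough to contain the eigenvalues of $\varphi$ and the images of all the $\tau$. This remains true when $K$ is enlarged. Let $\cX$ and $\cJ$ be the smooth models of $X$ and $J$ over $\O$.

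\subsubsection{\textbf{The $p$-adic class of a differential}}
Put $\cH:=H^1_{\mathrm{dR}}(J_F)$. Let $\Phi\in\Hom^\natural(J,J^\natural)$ be the lift of $\varphi$ given by \ref{lift}. It is killed by the minimal polynomial of $\varphi$. So $\Phi^*$ is diagonalizable on $\cH$, and its eigenvalues are eigenvalues of $\varphi$. By Weil's theorem, $q$ is not one of them. Let $\cH^u$ be the sum of the eigenspaces whose eigenvalue is a $p$-adic unit.

Let $(G,\xi)$ represent a class in $\Omega(J)$. For large $K$ the group $G$ is good. Let $j_G\in\Hom^\natural(J,G)$ be the lift of the identity of $J_k$, and set
\begin{equation}
\lambda(G,\xi):=j_G^*\,\xi\in\cH\;.
\end{equation}
By the uniqueness in \ref{lift}, this is additive in the pair $(G,\xi)$ and commutes with the action of $E$. It vanishes when $\xi$ comes from an affine quotient $G'$ of $G$, because $\Hom^\natural(J,G')=0$. So $\lambda(G,\xi)$ depends only on the class of the pair. We write $\lambda(\omega)$ for its value on $[\omega]$.

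On the $\tau$-eigenspace of $Z$ in $\cH$, the eigenvalues of $\Phi^*$ are of the form $\rho(\varphi)$, with $\rho$ extending $\tau$. Therefore
\begin{equation}\label{easy}
[\omega]\in\Oet(J)\quad\Longrightarrow\quad\lambda(\omega)\in\cH^u\;.
\end{equation}
The converse is the only place where transcendence is used.

\begin{proposition}\label{hard}
If $\lambda(\omega)\in\cH^u$, then $[\omega]\in\Oet(J)$.
\end{proposition}
\dem Let $(G,\xi)$ represent $[\omega]$. Let $Q(Y)=\sum_{i=0}^rc_iY^i\in K[Y]$ be the product of the factors $Y-\beta$, over the unit eigenvalues $\beta$ of $\varphi$. On $G^{r+1}$ consider
$$\xi':=\sum_{i=0}^rc_i\,\mathrm{pr}_i^*\xi\;,\qquad j':=(j_G\circ\Phi^i)_{0\leq i\leq r}\in\Hom^\natural(J,G^{r+1})\;.$$
The form $\xi'$ is defined over $K$, and $j'^*\xi'=Q(\Phi^*)\lambda(\omega)=0$. Let $H$ be the largest connected subgroup on which $\xi'$ vanishes. By Poincar\'e's reducibility theorem there is an idempotent matrix $\varepsilon=(\varepsilon_{il})$, with entries in $E$, whose image is $\pi(H)\subset J^{r+1}$.

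The class of $(G^{r+1},\xi')$ restricts to zero in $\Omega(\pi(H))$. Pulling it back by the columns of $\varepsilon$ gives
\begin{equation}\label{columns}
\sum_ic_i\,\varepsilon_{il}^*[\omega]=0\;,\qquad l=0,\ldots,r\;.
\end{equation}
On the other hand $1-\varepsilon$ factors through $J^{r+1}/\pi(H)$. So Theorem \ref{subgroup} gives, in $\End^0(J_k)$,
\begin{equation}\label{rows}
\varphi^i=\sum_l\varepsilon_{il}\,\varphi^l\;,\qquad i=0,\ldots,r\;.
\end{equation}

The morphism $E\otimes_ZZ[\varphi]\to\End^0(J_k)$ is injective. Indeed its source is a semi-simple algebra with center $Z[\varphi]$, and it is injective on this center. So \eqref{rows} holds in $E\otimes_ZZ[\varphi]$. This algebra acts on the right on $\Omega(J)\otimes_ZZ[\varphi]$, and by \eqref{columns} we obtain
$$\sum_ic_i[\omega]\otimes\varphi^i=\sum_l\Bigl(\sum_ic_i\,\varepsilon_{il}^*[\omega]\Bigr)\otimes\varphi^l=0\;.$$
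Let $\rho:Z[\varphi]\to\Qb$ extend $\tau$. Apply the map $x\otimes z\mapsto\rho(z)\,x_\tau$, where $x_\tau$ is the component of $x$ in $\Omega(J)_\tau$. We get $Q(\rho(\varphi))\cdot[\omega]_\tau=0$. If $[\omega]_\tau\neq 0$, then $\rho(\varphi)$ is a unit for every such $\rho$, and $\tau$ is \'etale. \CVD

\subsubsection{\textbf{Bounded primitives}}
We now relate $\cH^u$ to solvability. Fix $x_0\in X(K)$ whose residue disk contains no pole of $\omega$. Let $a:\cX\to\cJ$ and $\alpha:X\dashrightarrow G:=J_{\mathfrak{m}}$ be the canonical maps sending $x_0$ to $0$, and write $\omega=\alpha^*\xi$.

Choose a nonempty finite set $\Delta\subset X(K)$, containing the support of $\mathfrak{m}$ and disjoint from the residue disk of $x_0$. Let $U=\mathrm{Spf}\,R$ be the complement in $\widehat{\cX}$ of the reduction of $\Delta$, and put $R_F:=R[1/p]$. The regular functions on $X_K\setminus\Delta$ are dense in $R_F$. We take $\Delta$ so large that there is an \'etale coordinate $t\in R$ vanishing at $x_0$, and that the torsor $a^*\cG$ is trivial on $U$.

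Choose a trivialization passing through $0$ at $x_0$. The toric coordinates of $\alpha$ are then units of $R_F$ with value $1$ at $x_0$. They lie in $R^\times$, because $R/\varpi$ is a domain. After enlarging the model $\cG$, the additive coordinates lie in $R$. So $\alpha$ is a morphism $U\to\widehat{\cG}$.

Expansion at $x_0$ embeds $R_F$ in the ring $\mathcal{E}:=\O[[t]][1/p]$ of bounded series. The $q$-th power map of $R/\varpi$ has a unique $\O$-linear lift $\mathrm{Fr}$ with $\mathrm{Fr}(t)=t^q$. On expansions it is $f(t)\mapsto f(t^q)$. The ring $R$ is free over $\mathrm{Fr}(R)$, with basis $1,t,\ldots,t^{q-1}$. Hence $R$ is stable under Dwork's operator
$$\psi\Bigl(\sum a_nt^n\Bigr):=\sum a_{qn}t^n\;.$$
Let $e:U\to\widehat{\cJ}^\natural$ be a lift of $a$. For $\eta\in\cH$ we denote by $f_\eta\in tF[[t]]$ the primitive of $e^*\eta$.

\begin{lemma}\label{congruences}
The following hold.
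\begin{enumerate}
\item There are $g\in R_F$, $u_i\in R^\times$ and $c_i\in K$ such that
$$\omega=e^*\lambda(\omega)+dg+\sum_ic_i\frac{du_i}{u_i}\;.$$
The sum can be taken empty if $\xi$ vanishes on the torus of $G$.
\item For all $\eta\in\cH$, one has $f_{\Phi^*\eta}(t)-f_\eta(t^q)\in R_F$.
\end{enumerate}
\end{lemma}
\dem (1) Let $n\geq 1$ be such that $nj_G$ is a homomorphism, and put $\delta:=n\alpha-(nj_G)\circ e\in\cG(R)$. Its image in $\cJ(R)$ is zero modulo $\varpi$. So $\delta$ is congruent modulo $\varpi$ to a point $\delta'$ of $(\Gm^r\times\Ga^s)(R)$. By \eqref{log},
$$n\omega-n\,e^*\lambda(\omega)=\delta'^*\xi+d\bigl(\xi(\log(\delta-\delta'))\bigr)\;,$$
and the right hand side has the required form.

(2) Let $n\geq 1$ be such that $n\Phi$ is a homomorphism. By \ref{mod p}, the reduction of $pn\Phi$ is $pn$ times the Frobenius endomorphism of $J_k^\natural$. So $pn\Phi\circ e$ and $pn\,(e\circ\mathrm{Fr})$ are congruent modulo $\varpi$. Apply \eqref{log} to their difference. \CVD

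For an unramified base the next statement is due to Katz \cite{Ka1}. We give a direct proof.

\begin{proposition}\label{bounded primitive}
Let $\eta\in\cH$. Then $f_\eta\in\mathcal{E}$ if and only if $\eta\in\cH^u$.
\end{proposition}
\dem By \ref{congruences}-(2), the classes with bounded primitive form a subspace stable under $\Phi^*$. We may therefore assume that $\eta$ is an eigenvector, with eigenvalue $\beta$. Put $f:=f_\eta$. Then $r:=f(t^q)-\beta f(t)$ lies in $R_F$, and $r(0)=0$.

If $|\beta|=1$, then $f=-\sum_{n\geq 0}\beta^{-n-1}r(t^{q^n})$ for the $t$-adic topology, and $f$ is bounded.

Suppose that $|\beta|<1$ and that $f$ is bounded. We have $f=\psi(r)+\beta\psi(f)$, hence
$$f=\sum_{n\geq 0}\beta^n\psi^{n+1}(r)\in R_F\;.$$
Cover $\widehat{\cX}$ by affine opens $U_i$, with lifts $e_i:U_i\to\widehat{\cJ}^\natural$ of $a$. On $U\cap U_i$ the function $f_i:=f+\eta(e_i-e)$ is a primitive of $e_i^*\eta$, which is regular on $U_i$. At a point of $U_i\setminus U$, expand $f_i$ as a two-sided series in a local coordinate. Its derivative has no term of negative degree, so the same is true of $f_i$. Thus $f_i$ extends to $U_i$, and the cocycle $(e_i^*\eta,\eta(e_i-e_l))$ is a coboundary. This means that $a^*\eta=0$ in $H^1_{\mathrm{dR}}(X_F)$. Since $a^*$ is an isomorphism, $\eta=0$, which is a contradiction. \CVD

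\begin{lemma}\label{holomorphic}
The space $\cH^u$ contains no nonzero form of the first kind.
\end{lemma}
\dem Let $\eta\in\cH^u$ be the pull-back of an invariant form on $J_F$. The group $\Z[\Phi]$ is finitely generated, so there is $n\geq 1$ such that all the $n\Phi^m$ are homomorphisms. Let $x\in\cJ(\O_{\Cp})$ be a point of the formal group at the origin, and let $\tilde x$ be a lift of $x$ in the formal group of $\cJ^\natural$.

For large $m$, the endomorphism $\varphi^m$ kills $x$ modulo $\varpi$. Then $n\Phi^m(\tilde x)$ is congruent modulo $\varpi$ to a point of the vector subgroup. By \eqref{log} its logarithm lies in a bounded set, independent of $x$ and $m$. The forms $(\Phi^*)^{-m}\eta$ are also bounded, since $\eta\in\cH^u$. Hence
$$\eta(\log x)=n^{-1}\cdot\bigl((\Phi^*)^{-m}\eta\bigr)\bigl(\log(n\Phi^m(\tilde x))\bigr)$$
is bounded independently of $x$. But the points $x$ form a $p$-divisible group, so a bounded homomorphism from it to $\Cp$ is zero. Thus $\eta=0$. \CVD

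\subsubsection{\textbf{Proof of Theorem \ref{main}}}
Let $f\in tF[[t]]$ be the primitive of $\omega$. For $u\in 1+t\O[[t]]$ one has $u(t^q)\equiv u(t)^q\bmod\varpi$, because $k=\mathbb{F}_q$. Consequently
\begin{equation}\label{Dwork}
(\log u)(t^q)-q\,(\log u)(t)\in\mathcal{E}\;.
\end{equation}

Suppose that $\omega$ is solvable. By \eqref{integral} we can apply \eqref{Dwork} to $y=\exp(f)$. We can also apply it to the functions $u_i/u_i(x_0)$ of \ref{congruences}-(1). Writing $\lambda:=\lambda(\omega)$, we obtain $f_\lambda(t^q)-qf_\lambda(t)\in\mathcal{E}$. By \ref{congruences}-(2) and \ref{bounded primitive}, the class $(\Phi^*-q)\lambda$ lies in $\cH^u$. As $q$ is not an eigenvalue of $\Phi^*$, we have $\lambda\in\cH^u$. Proposition \ref{hard} now gives assertion (1).

Conversely, let $[\omega]\in\Oet(J)$. By \eqref{easy} and \ref{bounded primitive}, the series $f_{\lambda(\omega)}$ is bounded. With the notation of \ref{congruences}-(1), choose by density functions $h_i\in K(X)\cap R^\times$ with $h_i\equiv u_i\bmod\varpi$. Then $\log(u_i/h_i)\in R_F$. So the form
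$$\omega':=\omega-\sum_ic_i\frac{dh_i}{h_i}$$
has no pole in the residue disk of $x_0$, and its primitive $f'\in tF[[t]]$ is bounded. For large $m$ the series $\exp(p^mf')$ lies in $1+t\O[[t]]$. Hence $p^m\omega'$ is solvable, and its class is $p^m[\omega]$. \CVD

\subsubsection{\textbf{Proof of Theorem \ref{one prime}}}
Let $(G,\xi)$ represent a class in $\Omega(J)$, and let $\mathbb{T}$ be the torus of $G$. Push-out defines a homomorphism from the character group $X^*(\mathbb{T})$ to $J^\vee(\Qb)$. Its kernel consists of the characters that extend to $G$. The restriction of $\xi$ to $\mathbb{T}$ is an element of $X^*(\mathbb{T})\otimes\Qb$, and we denote by $\kappa(G,\xi)$ its image in $J^\vee(\Qb)\otimes\Qb$. This is additive in the pair, and it vanishes if $\xi$ comes from an affine quotient. So it defines an $E$-equivariant linear map
$$\kappa:\Omega(J)\longrightarrow J^\vee(\Qb)\otimes\Qb\;.$$

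Integer multiples of a solvable form are solvable, so we may assume that the residues of $\omega$ are integers. We take $\mathfrak{m}$ reduced. Then $G=J_{\mathfrak{m}}$ is an extension of $J$ by $\mathbb{T}$, and $\xi$ restricts on $\mathbb{T}$ to $d\chi/\chi$, where $\chi$ is the character given (up to sign) by the residues. Thus $\kappa([\omega])=P\otimes 1$, where $P$ is the image of $\chi$ in $J^\vee(\Qb)\otimes\Q$.

The $Z$-module generated by $P$ is isomorphic to a product of some of the fields composing $Z$. So the set of $\tau$ with $(P\otimes 1)_\tau\neq 0$ is stable under complex conjugation. By \ref{main} all these $\tau$ are \'etale. By \ref{conjugate} there are none, and $P=0$.

Hence a power $\chi^n$ extends to a character $\tilde\chi$ of $G$. The form $n\xi-d\tilde\chi/\tilde\chi$ vanishes on $\mathbb{T}$, so it comes from an invariant form $\eta$ on $J$. With $h:=\tilde\chi\circ\alpha$ we have
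$$n\omega=\frac{dh}{h}+a^*\eta\;,\qquad\eta=n\lambda(\omega)\;.$$
By \ref{main} and \eqref{easy} we have $\eta\in\cH^u$. Lemma \ref{holomorphic} gives $\eta=0$. \CVD

\specialsection{\textbf{Applications}}

\subsection{The differential Galois group in arbitrary rank}\label{higher rank}
Let $V$ be a smooth projective connected variety over $\Qb$ with good reduction. Let $\mathcal{M}$ be a vector bundle with integrable connection on $V$, defined over $\Qb$. We call $\mathcal{M}$ \emph{solvable} if it has a basis of horizontal analytic sections on some residue polydisk. This holds whenever $\mathcal{M}$ defines a convergent isocrystal on $V_k$.

\begin{theorem}\label{radical}
Let $\mathcal{M}$ be solvable, with differential Galois group $\mathbf{G}$. Then the radical of $\mathbf{G}^0$ is unipotent. In particular $\det\mathcal{M}$ has finite order, and $\mathbf{G}^0$ is semi-simple if $\mathcal{M}$ is.
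\end{theorem}
\dem We may assume $\dim V\geq 1$. By Bertini's theorem, after enlarging $K$, there is a smooth complete intersection curve in $V_k$ through the center of the given polydisk. Lifting its equations gives a curve $X\subset V$ with good reduction, on which $\mathcal{M}$ is solvable. For any complex embedding, $\mathbf{G}$ is the Zariski closure of the monodromy group, and $\pi_1(X)\to\pi_1(V)$ is surjective by Lefschetz's theorem. So we may assume $V=X$.

Every object of the Tannakian category generated by $\mathcal{M}$ is trivial on the given residue disk. This applies to the direct image of $\O_Y$, where $Y\to X$ is the finite \'etale Galois covering with group $\mathbf{G}/\mathbf{G}^0$. Hence $Y$ splits over the disk.

We check that $Y$ has good reduction. Choose $x_0\in X(K)$ in the disk, with $K$-rational fiber in $Y$, and let $\mathcal{Y}$ be the normalization of $\cX$ in $Y$. An analytic function on the disk, defined over $F$ and integral over $\O[[t]]$, is bounded by $1$ and so lies in $\O[[t]]$. The sections of $Y$ over the disk therefore come from sections of $\mathcal{Y}$ over $\mathrm{Spec}\,\O[[t]]$. The pull-back of $\mathcal{Y}$ to $\mathrm{Spec}\,\O[[t]]$ is normal, by excellence, so it is the disjoint union of these sections. Thus $\mathcal{Y}\to\cX$ is \'etale above one point of $X_k$, hence above its generic point. By Zariski-Nagata purity it is \'etale everywhere.

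The pull-back of $\mathcal{M}$ to $Y$ is then solvable, with Galois group $\mathbf{G}^0$. A character of $\mathbf{G}^0$ corresponds to a solvable line bundle with connection on $Y$. Choose a rational section of it, and a residue disk containing no zero or pole of this section. By transfer the connection is trivial on this disk too. So its connection form is solvable, with simple poles and integer residues. By Theorem \ref{one prime} the character has finite order, and hence it is trivial. A connected linear algebraic group without nontrivial characters has unipotent radical. \CVD

\subsection{Complements and examples}\label{complements}

\subsubsection{\textbf{A converse to Eisenstein's theorem}}
\begin{corollary}
Let $X$ be a smooth projective connected curve over $\Qb$, and let $\omega$ be a form over $\Qb$ with at most simple poles and rational residues. The following assertions are equivalent:
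\begin{enumerate}
\item the solutions of $dy=\omega y$ are algebraic;
\item $\omega$ is solvable at all places above almost all primes;
\item $\omega$ is solvable at one place of good reduction.
\end{enumerate}
\end{corollary}
\dem If $y$ is algebraic, then $n\omega=dh/h$ for some $n\geq 1$ and some rational function $h$. At a place of good reduction not dividing $n$, the binomial series $(h/h(x_0))^{1/n}$ converges on any residue disk without zeros or poles of $h$. So (1) implies (2), which implies (3). Theorem \ref{one prime} shows that (3) implies (1). \CVD

\subsubsection{\textbf{The accessory parameter of Lam\'e's equation}}
\begin{corollary}
Let $X:v^2=4x^3-g_2x-g_3$ be an elliptic curve over $\Qb$ with good reduction, let $\partial:=v\,d/dx$, and let $b\in\Qb$ not be a root of the cubic. If the equation
$$\partial^2y=(2x+b)\,y$$
has generic radius of convergence $1$, then all its solutions are algebraic.
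\end{corollary}
\dem Let $(b,\pm w)$ be the two points of $X$ above $b$. By Hermite's classical formula, the equation has a basis of solutions $y_\pm$ with
$$\frac{dy_\pm}{y_\pm}=\frac{v\mp w}{2(x-b)}\cdot\frac{dx}{v}\;.$$
These two forms have simple poles with residues $\pm1$, and they are solvable by transfer. Apply Theorem \ref{one prime}. \CVD

\subsubsection{\textbf{The hypotheses are necessary}}
\begin{example}
Let $X$ be the curve $v^2=x^3-x$, and let $p\equiv 1\bmod 4$. The reduction is ordinary and $\varphi\in Z=\Q(i)$, so exactly one of the two characters of $Z$ is \'etale. By \eqref{easy} and \ref{holomorphic} it is not the character of $dx/v$. It is therefore the character of $x\,dx/v$. The proof of \ref{main}-(2) shows that $p^m\,x\,dx/v$ is solvable for large $m$. This form is not elementary. So irregular singularities cannot be allowed in \ref{one prime}, nor factors of type IV in \ref{no type IV}.
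\end{example}

\begin{remark}\label{sharpness}
Theorem \ref{one prime} fails for forms defined only over $F$. Let $X$ be an ordinary elliptic curve, and let $\eta\in\cH^u$ be small and nonzero. The exponential of the \v{C}ech cocycle of $\eta$ is a line bundle with connection of infinite order. Its local solution $\exp(f_\eta)$ lies in $1+t\O[[t]]$, by \ref{bounded primitive}.

It also fails without good reduction. Let $X$ be an elliptic curve over $\Q$ with split multiplicative reduction at $p$, and let $u$ be the coordinate of Tate's uniformization. A suitable nonzero invariant form over $\Q$ is equal to $c\,du/u$, with $c\in\Z_p$. The solution $u^c$ is transcendental, and it converges on the disk $|u-1|<1$.
\end{remark}

\end{document}
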